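\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\dfn}{\textbf}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Ent}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bd}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ball}{Ball}

\begin{document}

\title{The stable range for group actions on surfaces}
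\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Orientation-preserving actions of a finite group $G$ on closed surfaces are
classified by homological invariants when the quotient has large genus. We show
that for every $G\le S_n$, and for arbitrary branching, genus
$12\,d(G)+(\log n)^{O(1)}$ is large enough, where $d(G)$ is the number of
generators. The proof rests on a new product theorem for the symmetric group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group. A \dfn{$G$-surface} will mean a closed, connected,
oriented surface $X$ with a faithful orientation-preserving action of $G$.
Isomorphisms are equivariant orientation-preserving homeomorphisms.

For the group of order two, Dugger \cite{D} builds all actions from a few
basic ones by surgery, and tells them apart by computable invariants. One of his
surgeries makes sense for every $G$: remove a free orbit of disks and sew in
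$|G|$ punctured tori. This operation, called \dfn{stabilization}, raises the genus
of $X/G$ by one. It leads to three questions:
\begin{itemize}
\item[(Q1)] When is every $G$-surface a stabilization?
\item[(Q2)] When can a stabilization be cancelled from an isomorphism?
\item[(Q3)] When do homological invariants determine a $G$-surface?
\end{itemize}
All three have the answer ``when the genus of $X/G$ is large.'' The bounds that
we know of in the literature, for general $G$, are at least $|G|$. This is $n!$ for the
symmetric group, so they say little about coverings of a given surface.

Let $d(G)$ be the least number of generators of $G$. Let $L(G)$ be the least
number $L\ge2$ such that $\log\log|G|\le L$, and such that $\log|S|\le L$ for each
composition factor $S$ that is neither cyclic nor alternating.

\begin{thm}\label{th:main}
There is an absolute constant $C$ with the following property. If
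\[ g\ge 12\,d(G)+L(G)^C \]
then stabilization is a bijection from the isomorphism classes of $G$-surfaces with
quotient genus $g$ to those with quotient genus $g+1$.
\end{thm}

The bound does not depend on the branching. Together with the known stable
classification, the theorem answers (Q3) as well.

\begin{cor}\label{co:classify}
In the range of Theorem~\ref{th:main}, the free $G$-surfaces with quotient genus $g$
correspond bijectively to the elements of $H_2(G;\Z)$. Arbitrary $G$-surfaces with quotient
genus $g$ are classified, up to automorphisms of $G$, by the homological invariant
$\eps$ of \cite{CLP}.
\end{cor}

\begin{cor}\label{co:perm}
There is an absolute constant $C'$ such that for every $n\ge3$ and every $G\le S_n$
these statements hold whenever $g\ge 12\,d(G)+(\log n)^{C'}$.
\end{cor}

So for a monodromy group of degree $n$ with boundedly many generators,
polylogarithmic genus suffices. For instance, when $n\ge8$ and
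$g\ge24+(\log n)^{C'}$ there are exactly two topological types of unramified
covers of degree $n$ with monodromy $S_n$, and exactly two with monodromy $A_n$.

\begin{remark}
Neither term in Theorem~\ref{th:main} can be deleted. There are no free actions with
$2g<d(G)$. Also, every surface group of genus at least two has finite simple
characteristic quotients \cite{FL}. These groups have two generators, and the
resulting actions are not stabilizations.

We make no claim that the second term is optimal. In particular, we have not been
able to replace $\log|S|$ by $\log\log|S|$ for composition factors of Lie type.
Actions that reverse orientation are not treated here.
\end{remark}

\subsection{The main ingredient}
We climb a normal series of $G$. Abelian layers turn out to cost no genus
at all, and the remaining layers reduce to simple groups. The hard case is $A_n$,
where we show that the monodromies of simple closed curves form, in essence, an
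approximate group. The following theorem is then applied.

Call a probability measure on $S_n$ \dfn{$k$-mixing} if it carries each
injective $k$-tuple to each other one with probability between $(1-1/n)/(n)_k$ and
$(1+1/n)/(n)_k$, where $(n)_k=n!/(n-k)!$. This property is preserved by inversion,
by translation, and by lowering $k$.

\begin{thm}\label{th:product}
Let $n$ be large and put $\ell=\log n$. Let $\Lambda\subseteq S_n$ be symmetric, with
$1\in\Lambda$ and $|\Lambda^3|\le K|\Lambda|$. Assume that $\Lambda$ supports a
$6$-mixing measure. Assume also that for each $\theta\in[\ell^{-21},1/100]$, some element of
$\Lambda$ moves between $\theta n/2$ and $\theta n$ points. Then
\[ \min\bigl\{\log|\Lambda|,\ \log(n!/|\Lambda|)\bigr\}\le \ell^{O(1)}(1+\log K). \]
\end{thm}

\subsection{History and sources}
Nielsen classified the actions of cyclic groups, and Edmonds \cite{E} those of abelian groups.
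Livingston \cite{L} proved that two free actions become isomorphic after
stabilization exactly when they have the same class in $H_2(G;\Z)$.
Dunfield and Thurston \cite{DT} showed that stabilization is onto once $g\ge|G|$, and
deduced that it is eventually bijective. Catanese, L\"onne and Perroni \cite{CLP}
extended this to branched actions, with an inexplicit bound that depends on the
number of branch points. Putman \cite{P} proved a related homological
stability theorem, in a range linear in $|G|$.

Several of our devices are borrowed. The use of $6$-transitivity in
Proposition~\ref{pr:products} comes from \cite{DT}. Proposition~\ref{pr:abelian} is
an analog for surfaces of Dunwoody's argument on Nielsen equivalence \cite{Du}.
Random subproducts are from \cite{BCFLS}. Shrinking a support by a choice among many
primes is from \cite{BLS}, and the final step for $A_n$ is Gowers's quasirandomness
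argument \cite{G}. The closest relative of Theorem~\ref{th:product} is the work of
Helfgott and Seress \cite{HS} on diameters, which uses words of polynomial length.
We can only afford polylogarithmic length, and we rely instead on the polynomial
Freiman--Ruzsa theorem \cite{GGMT}.

\subsection{Organization of the paper}
Section~\ref{se:moves} reduces (Q2) to (Q1). Section~\ref{se:random} studies the
monodromy of a random simple curve. Section~\ref{se:ext} treats group extensions and proves
Theorem~\ref{th:main}, assuming the alternating case. That case is settled in
Section~\ref{se:alt}, using Theorem~\ref{th:product}. The latter is proved in
Section~\ref{se:product}, which involves no surfaces.

\subsection{Notation and terminology}
Permutations act on the right, $x^y=y^{-1}xy$, and $|x|$ is the size of the support
of a permutation $x$. Implied constants are absolute. We use these consequences of the
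classification of finite simple groups. A $6$-transitive group of degree $n\ge25$
contains $A_n$. A nonabelian simple group has two generators, order divisible by $4$, and
solvable outer automorphism group.

\section{Moves and cancellation}\label{se:moves}

This section translates the problem into algebra and shows that cancellation follows
formally from the existence of trivial handles.

\subsection{States}
Let $\Sigma$ be the boundary connected sum of $g$ one-holed tori, called
\dfn{handles}, followed by $r$ once-punctured disks. Its fundamental group $\pi$ is free on
$a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_r$, and its boundary word is
$\bd=\prod a_ib_ia_i^{-1}b_i^{-1}\prod c_j$. The mapping class group $\Gamma$ acts on
$\pi$, fixing $\bd$. A \dfn{block} $V$ is a run of consecutive handles. It has its own
$\pi_V$, $\bd_V$ and $\Gamma_V$, as does any final segment of $\Sigma$. The group $\Gamma$ is generated by
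classes supported on two consecutive handles, or on the last handle together
with the punctures \cite[Chapter 4]{FM}.

A \dfn{state} is a homomorphism $\phi\colon\pi\to G$. States in one $\Gamma$-orbit
are \dfn{equivalent}. Isomorphism classes of $G$-surfaces correspond to
classes of states with image $G$, $\phi(\bd)=1$ and all $\phi(c_j)\ne1$.

Each substitution below is an automorphism fixing the boundary word, and so comes from
$\Gamma$. Generators that are not mentioned are fixed.
\begin{itemize}
\item[(M1)] On one handle, $(a,b)\mapsto(ab,b)$ or $(a,b)\mapsto(b^{-1},bab^{-1})$.
\item[(M2)] On adjacent blocks, $(U,V)\mapsto(\bd_UV\bd_U^{-1},U)$ or its inverse.
\item[(M3)] On a block $V$ followed by a handle $(a,b)$, with $e=\bd_Va$:
\[ (V,a,b)\mapsto(e^{-1}Ve,\ e^{-1}ae,\ be). \]
\item[(M4)] With $c=b_1a_1^{-1}b_1^{-1}$ and $e=ca_2$:
\[ (a_1,b_1,a_2,b_2)\mapsto(a_1,\ a_2^{-1}b_1,\ e^{-1}a_2e,\ b_2a_2^{-1}ca_2). \]
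\end{itemize}

An element of $\pi$ is \dfn{simple} if it lies in the orbit of $a_1$. The $a_i$,
the $b_i^{-1}$ and the $a_gc_j$ are simple, so simple elements generate $\pi$ when $g\ge1$.
Move (M4) sends $b_1^{-1}$ to $b_1^{-1}a_2$ and $c$ to $a_2^{-1}ca_2$. A change of
coordinates then gives:
\begin{itemize}
\item[(S)] If $u$ is simple in one block and $v$ is simple in a later block, then $uv$ and
$v^{-1}uv$ are simple in any block containing both.
\end{itemize}

\subsection{Slides}\label{se:slides}
Suppose $g\ge2$, and let $R$ be everything after the first handle. Put
$\pi'=\pi_R*\langle c\rangle$. Let $\Theta\le\Gamma$ be generated by the
$\Gamma_R$-conjugates of (M4). Every $\theta\in\Theta$ fixes $a_1$, preserves $\pi'$,
and acts trivially on $\pi'/\langle\!\langle c\rangle\!\rangle=\pi_R$. Moreover
$\theta(b_1)=\tilde w_\theta b_1$ with $\tilde w_\theta\in\pi'$. Let $w_\theta$ be the
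image of $\tilde w_\theta$ in $\pi_R$. Then $\theta\mapsto w_\theta$ is an
anti-homomorphism $\Theta\to\pi_R$, and it is onto because simple elements generate.

Classes of states can be concatenated, provided the left factor has no
punctures. By (M2), an unpunctured state with $\phi(\bd)=1$ commutes with all unpunctured states. Two such
states are the trivial handle $t=(1,1)$ and $z=(1,x_1,\dots,1,x_d)$, where
$x_1,\dots,x_d$ generate $G$ and $d=d(G)$. Stabilization is multiplication by $t$.
If $\phi(a_1)=1$, then slides multiply $\phi(b_1)$ by an arbitrary element of $\phi(\pi_R)$ and
change nothing else. This proves:

\begin{lemma}\label{le:kill}
If $y$ has positive genus and image $G$, then $(1,x)\,y=ty$ for all $x\in G$. In
particular $zy=t^dy$.
\end{lemma}

Write $\cD(G,g_1)$ for this assertion: every class of genus greater than $g_1$ with image $G$,
with any number of punctures, equals $ty$ for some $y$ with image $G$.

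\begin{prop}\label{pr:cancel}
Assume $\cD(G,g_1)$, with $g_1\ge1$. If $y,y'$ have image $G$ and genus
$g\ge3(g_1+2d+1)$, then $ty=ty'$ implies $y=y'$.
\end{prop}

\begin{proof}
Put $e=2d+1$. Split $g+1$ handles into three blocks, each of length at least $g_1+e$. A state $\phi$
of genus $g+1$ then determines classes $u_1,u_2,u_3$ and a class $p$ for the punctures. Each $zu_i$ has
image $G$, so $zu_i=t^ey_i$ for some $y_i$. Define $\delta(\phi)$ to be the product
$zu_1u_2u_3p$ with one factor $u_i$ replaced by $y_i$.

For $j\ne i$, move $z$ next to $u_j$. This shows that $\delta(\phi)$ is $t^e$ times the product
$u_1u_2u_3p$ with both $u_i$ and $u_j$ replaced. That expression is symmetric in $i$ and $j$. So
$\delta(\phi)$ depends neither on $i$ nor on the choice of $y_i$. Each generator of $\Gamma$ is supported entirely to
one side of some block. Computing with that block shows that $\delta$ is constant on
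classes.

Let $q$ be the length of the first block. Write $y=t^{q-1}y_0$, where $y_0$ has image $G$, and
represent $ty$ by a state with $u_1=t^q$. Taking $y_1=zt^{q-e}$ gives
$\delta(ty)=z^2t^{q-e}y_0=t^{q-1}y_0=y$.
\end{proof}

\section{Random simple curves}\label{se:random}

Here there are no punctures, and $\phi$ is chosen uniformly from one
$\Gamma$-orbit. The image of $\phi$ is constant, and the law of $\phi(u)$ is the same for all simple $u$.

\begin{lemma}\label{le:generate}
Let the image of $\phi$ act on a finite set $Y$. A given block of $h$ handles has the
same orbits on $Y$ as the whole image, except with probability at most $|Y|(7/8)^h$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is transitive and, by (M2), that the block is initial. Condition on the first
$j$ handles, and suppose they have $N\ge2$ orbits. Fix one of these. In every state
under consideration, some later generator fails to preserve it.

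Choose at random either the family of later $a_i$ or the family of later $b_i^{-1}$, and take a random ordered
subproduct. With probability at least $1/4$ it fails to preserve the orbit. Nonempty
subproducts are simple in the later block, by (S). So by invariance $\phi(a_{j+1})$
fails to preserve the orbit with probability at least $1/4$. Hence the first $j+1$ handles have on average
at most $7N/8$ orbits. Now iterate.
\end{proof}

\begin{prop}\label{pr:mix}
Suppose the image of $\phi$ is transitive on $Y$, with $|Y|\ge2$, and that $g\ge C\log^2|Y|$ for a
suitable absolute $C$. Then the operator $\Ex\,\phi(a_1)$ has norm at most $|Y|^{-3}$ on
the space $W$ of real functions on $Y$ with mean zero.
\end{prop}

\begin{proof}
We first show that genus $O(\log|Y|)$ gives norm at most $1/2$.

Consider the Hilbert space of $W$-valued functions $F$ on the orbit. Let $w\in\pi$ act
by $(wF)(\phi)=\phi(w)F(\phi)$. Suppose $F$ is invariant under the mapping classes of the
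first $h$ handles. Then $\psi=\langle wF,F\rangle$ and $\delta(F)=\|wF-F\|$ are
the same for all $w$ that are simple in those handles. Put $m=1024$ and $h'=h-2m$, and define
\[ u_i=a_{h'+1}\cdots a_{h'+i},\qquad
F^-=\frac1m\sum_{i\le m}u_iF,\qquad F^+=\frac1m\sum_{m<i\le2m}u_iF. \]
Let $j<i$, and let $w$ be simple in the first $h'$ handles. By (S), both $u_j^{-1}u_i$
and $u_j^{-1}wu_i$ are simple. Hence
\[ \|F^\pm\|^2=\psi+\frac{\delta(F)^2}{2m},\qquad
\langle F^+,F^-\rangle=\langle wF^+,F^-\rangle=\psi. \]
So $F^+$ and $wF^+$ both lie at distance $\delta(F)/\sqrt m$ from $F^-$. The function $F^+$
is invariant under the mapping classes of the first $h'$ handles, and
\[ \delta(F^+)\le\delta(F)/16,\qquad \|F^+-F\|\le\delta(F). \]

Start with a constant function $F_0=v$, where $\|v\|=1$, and put $F_{j+1}=F_j^+$.
Stop after $J$ steps, when $h_0$ handles remain. Then $\|F_J-F_1\|\le1/4$, and
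$\|F_J(\phi)\|\le1$ for every $\phi$. If the first $h_0$ handles are transitive on $Y$, then
connectedness of the Schreier graph gives $\|f\|\le|Y|^{3/2}\max_s\|\phi(s)f-f\|$ for $f\in W$.
Here $s$ runs over their $2h_0$ simple generators. By Lemma~\ref{le:generate},
\[ \|F_J\|^2\le|Y|(7/8)^{h_0}+2h_0|Y|^3(2\cdot16^{-J})^2. \]
This is at most $1/16$ for suitable $h_0,J=O(\log|Y|)$. Thus $\|v^+\|\le1/2$. For any
other unit vector $v'$ we get
$\langle\Ex\phi(a_1)v,v'\rangle=\langle v^+,v'^-\rangle\le1/2$.

Now take $k=O(\log|Y|)$ disjoint blocks, each of length a large multiple of $\log|Y|$. All of them are transitive,
except with probability $|Y|^{-3}/2$. Conditionally on the orbit of each block under its own mapping class
group, the blocks are independent and uniform. The product of their first generators is simple. So
the norm is at most $2^{-k}+|Y|^{-3}/2$.
\end{proof}

Write $\cT(G,h)$ for this assertion: every unpunctured state of genus at least $h$ with image
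$G$ sends some simple element to $1$. Taking $Y=G$ in Proposition~\ref{pr:mix} gives
\begin{equation}\label{eq:crude}
\cT\bigl(G,\,C\log^2|G|\bigr)\qquad\text{for every }G\ne1.
\end{equation}

\section{Extensions}\label{se:ext}

We now prove the main theorem, granting the following result from Section~\ref{se:alt}.

\begin{thm}\label{th:alt}
For large $n$, the assertion $\cT(A_n,h)$ holds with $h=(\log n)^{O(1)}$.
\end{thm}

\subsection{Abelian layers}
A chief series can be very long, so it is essential that the next step loses nothing.

\begin{prop}\label{pr:abelian}
Let $N$ be an abelian minimal normal subgroup of $G$, and let $g_1\ge2d+4$ with $d=d(G)$. Then
$\cD(G/N,g_1)$ implies $\cD(G,g_1)$.
\end{prop}

\begin{proof}
Write $N$ additively. It is a simple $\F_p[G/N]$-module. By hypothesis we may assume that the
first handle of $\phi$ takes values in $N$ and that $\pi_R$ maps onto $G/N$. If the first
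handle is trivial we are done. Otherwise (M1) lets us assume $\phi(a_1)\ne0$, so that $\phi(c)\ne0$.

Let $K$ be the kernel of $\pi_R\to G/N$, and put $\Theta_0=\{\theta\in\Theta:w_\theta\in K\}$. For
$\theta\in\Theta_0$ the states $\phi$ and $\phi\theta$ agree modulo $N$ and agree on $c$. On $\pi'$
they therefore differ by a cocycle $z_\theta\in Z=Z^1(\pi_R;N)$. For $x\in\pi'$ the word $\theta(x)x^{-1}$ is a
product of conjugates of $c^{\pm1}$. So $z_\theta$ depends only on $\phi(c)$ and on $\phi$ modulo $N$, and
$\theta\mapsto z_\theta$ is a homomorphism. Let $\cZ$ be its image. We claim that
\begin{equation}\label{eq:Z}
|\cZ|\ge|N|^{d+4}.
\end{equation}

The group $\Theta$ acts on $M=Z^1(\pi';N)$ by precomposition. It fixes the subspace $Z$, and it
acts irreducibly on $M/Z\cong N$ through $\Theta/\Theta_0$. If $f\in M$ satisfies $f(c)=\phi(c)$, then
$z_\theta=f\theta-f$. The translates of $f$ span $M/Z$, and $\Theta_0$ is normal in $\Theta$.
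So $\Theta_0$ acts trivially on $M/\cZ$. Now $\Theta/\Theta_0$ has $d$ generators $\tau$,
and each $\tau-1$ kills $Z$. Hence $[M,\Theta]$ has dimension at most $\dim\cZ+d\dim N$.

On the other hand, conjugating (M4) by (M2) gives, for each $i\ge2$, a slide that sends
$b_i$ to $b_ia_i^{-1}ca_i$ and fixes all later handles. So evaluation at
$b_2,\dots,b_g$ maps $[M,\Theta]$ onto $N^{g-1}$. Since $g-1\ge2d+4$, this proves \eqref{eq:Z}.

Put $F(\theta)=\phi\theta(b_1)\in N$. From
$\theta\theta'(b_1)=\theta(\tilde w_{\theta'})\theta(b_1)$ we get
\[ F(\theta\theta')-F(\theta')=F(\theta)-F(1)+z_\theta(w_{\theta'}). \]
Choose $\theta,\theta'$ uniformly in the finite quotient through which $\Theta_0$ acts on states. Let $\chi$ be
a nontrivial character of $N$. Apply $\chi$ to the last identity and average, first over $\theta'$. This gives
\[ |\Ex\,\chi(F(\theta))|^2\le\Pr\bigl(\chi\circ z_\theta\text{ is trivial on }K\bigr). \]
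The set $z_\theta(K)$ is a submodule of $N$. So the event on the right forces $z_\theta$ to factor through $G/N$,
and at most $|N|^d$ cocycles do so. Therefore $|\Ex\,\chi(F)|\le|N|^{-2}$, and Fourier inversion gives
$\Pr(F=0)\ge1/(2|N|)$.

If $\phi\theta(\pi_R)\ne G$, then it is a complement to $N$, and it determines $z_\theta$. There are at most
$|N|^d$ complements, so this has probability at most $|N|^{-4}$. Hence some $\theta$ has
$F(\theta)=0$ and $\phi\theta(\pi_R)=G$. Now apply (M1) and Lemma~\ref{le:kill}.
\end{proof}

\subsection{Semisimple layers}
Fix $L\ge2$. In the rest of this section all groups satisfy $L(G)\le L$, and $h\lesssim1$ means
$h\le L^{O(1)}$. By \eqref{eq:crude} and Theorem~\ref{th:alt}, each nonabelian composition factor $S$
satisfies $\cT(S,h)$ for some $h\lesssim1$.

\begin{prop}\label{pr:semisimple}
Let $N=S_1\times\dots\times S_m$ be normal in $G$, with the $S_i$ nonabelian simple. Assume
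$\cD(G/N,g_1)$ with $g_1\ge1$, and assume $\cT(N,h)$ with $h\lesssim1$. Then $\cD(G,g_1+h')$ holds for some
$h'\lesssim1$.
\end{prop}

\begin{proof}
If $S_i$ is alternating of degree at least $25$, let $Y_i$ be the set of injective $6$-tuples. Otherwise let
$Y_i=\Aut(S_i)$. Then $G$ acts on $Y=(\coprod Y_i)^2$, and $\log|Y|\lesssim1$. A subgroup of $N$ with the same orbits
as $N$ maps onto every $S_i$ and every $S_i\times S_j$, and so equals $N$. Enlarge $h$ so that
$|Y|(7/8)^h<1/2$.

Take a state with image $G$ and genus greater than $g_1+2h$. We may arrange that the block $V$ of the first
$2h$ handles takes values in $N$. Among all equivalent states with this property, choose one for which $V$ has
the fewest orbits on $Y$. Let $\cP$ be the partition into these orbits. By
Lemma~\ref{le:generate} we may assume that each half $V_1,V_2$ of $V$ has orbit partition $\cP$.
Let $R$ be the part after $V$, and let $J\le N$ consist of the elements that preserve every part of $\cP$. By
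minimality, any move that fixes $V_1$ and leaves the values of $V_2$ in $N$ must leave them in $J$.

Let $u$ be simple in $R$. After a change of coordinates in $R$, move (M3) conjugates $V_2$ by $\bd_{V_2}u$.
This changes its orbit partition to $\cP\phi(u)$, so $\cP\phi(u)=\cP$. It follows that $G$ permutes the
parts of $\cP$, and hence that $J$ is normal in $G$.

Next let $w\in\pi_R$ satisfy $\phi(w)\in N$. Sliding the last handle of $V$ along $w$ multiplies one of its
values by an element of $\phi(w)J$. Hence $\phi(w)\in J$. But $G=J\phi(\pi_R)$, so
$N=J\,(N\cap\phi(\pi_R))=J$.

Thus $V_1$ and $V_2$ both have image $N$. Use $\cT(N,h)$ on $V_1$ to make $\phi(a_1)=1$. Since $V_2$
and $R$ together have image $G$, Lemma~\ref{le:kill} applies.
\end{proof}

\begin{prop}\label{pr:products}
If $N=S_1\times\dots\times S_m$ with the $S_i$ nonabelian simple, then $\cT(N,h)$ holds for some $h\lesssim1$.
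\end{prop}

\begin{proof}
First let $N'$ be a product of at most six groups from among the $S_i$, with repetitions allowed. Adding one factor
at a time, Proposition~\ref{pr:semisimple} gives $\cD(N',g_1)$ with $g_1\lesssim1$. So
Proposition~\ref{pr:cancel} applies to $N'$.

An unpunctured state has a \dfn{lifted boundary}, namely the product of its commutators in the
universal central extension of $N'$. This is $\Gamma$-invariant. Let $x,x'$ have image $N'$, the same genus, and the same
lifted boundary. Choose $y$ with the inverse lifted boundary. Then $xy$, $yx'$ and $z$ are closed
states with image $N'$ and class zero in $H_2(N')$. By Livingston's theorem they agree up to powers of $t$. So
$zx'$, $xyx'$ and $xz$ agree up to powers of $t$, and therefore so do $x'$ and $x$. By cancellation
$x=x'$, once the genus exceeds a bound $\lesssim1$.

Now let $\phi=(\phi_i)$ have image $N$. The kernels of the $\phi_i$ are distinct. Consider their
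$\Gamma$-orbits $\Omega$. Any six or fewer distinct kernels from these orbits define a surjection onto a
product $N'$. We can choose the coordinate maps so that the lifted boundary depends only on which orbits are used.
By the previous paragraph, $\Gamma$ is $6$-transitive on each $\Omega$, and transitive on $\Omega\times\Omega'$ when
$\Omega\ne\Omega'$.

Each $\phi_i$ is equivalent to some $t^jy$, where $y$ has image $S_i$ and $j=\lceil L\rceil+2$. By Lemma~\ref{le:kill}
we may give these $j$ handles arbitrary values $(1,x)$. The resulting kernels are distinct. So each $\Omega$ has at least
$60^j\ge m+25$ members that contain $a_1$.

The group $\Gamma$ is perfect in genus at least three \cite[Chapter 5]{FM}, so its image on $\Omega$ is
$\Alt(\Omega)$. Its image in $\Alt(\Omega)\times\Alt(\Omega')$ cannot be the graph of an
isomorphism, since it is transitive on $\Omega\times\Omega'$. Hence $\Gamma$ maps onto $\prod_\Omega\Alt(\Omega)$. So one mapping class carries all $m$
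kernels to kernels containing $a_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $c(G)$ be the number of nonabelian composition factors. Let $G_0$ be the solvable radical of $G$, and let
$N/G_0$ be the socle of $G/G_0$, a product of $m\le c(G)$ simple groups. The action on these factors gives a map
from $G/N$ to the symmetric group of degree $m$, with solvable kernel. As $2^m$ does not divide $m!$ for $m\ge1$, we get
$4^{c(G/N)}\le2^m$. Thus $c(G/N)\le c(G)/2$.

By Propositions~\ref{pr:semisimple} and~\ref{pr:products}, passing from $G/N$ to $G/G_0$ costs genus $\lesssim1$.
By Proposition~\ref{pr:abelian}, passing from $G/G_0$ to $G$ costs nothing. There are $O(L)$ such
stages, so $\cD(G,g_1)$ holds with $g_1=2d+L^{O(1)}$. This makes stabilization surjective, and
Proposition~\ref{pr:cancel} makes it injective.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{co:classify} and~\ref{co:perm}]
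The first corollary is known for all sufficiently large $g$, by \cite{L,DT} and
\cite[Section 3]{CLP}. Its invariants are unchanged by stabilization, so Theorem~\ref{th:main} carries it down to the
stated range.

For the second, every composition factor of $G\le S_n$ is a composition factor of a primitive group of degree at most $n$. By
Mar\'oti \cite{M}, that group has order $n^{O(\log n)}$, or else it lies between $A_s^k$ and
$S_s\wr S_k$ with $k\le\log_2n$. Hence $L(G)=O(\log^2n)$.
\end{proof}

\section{Alternating groups}\label{se:alt}

This section deduces Theorem~\ref{th:alt} from Theorem~\ref{th:product}. There are no punctures, $n$ is large,
and $\ell=\log n$. From now on $h\lesssim1$ means $h\le\ell^{O(1)}$.

Call a block \dfn{full} if its image is $A_n$. Put $g_0=\lceil100\ell\rceil$. Apply
Lemma~\ref{le:generate} to $6$-tuples: within the orbit of a full state, any $\lesssim1$ blocks of length at least $g_0$ can be made full
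simultaneously. By Proposition~\ref{pr:mix}, the law of $\phi(a_1)$ on a full orbit is $k$-mixing once
the genus is at least $C(k\ell)^2$.

\subsection{Pairs of nearby values}

\begin{lemma}\label{le:near}
There is a $g_2\lesssim1$ with the following property. Let $B$ be the set of values of simple elements in a full state of genus at
least $g_2$. Then there is an $x_0\in B$ such that, for every $\theta\in[\ell^{-21},1/100]$, some $x\in B$ satisfies
$\theta n/2\le|x_0^{-1}x|\le\theta n$.
\end{lemma}

\begin{proof}
Put $\eps=\ell^{-21}/2$. Start from a state whose handles after the first form a full block, and let $x_0$ be its value on $a_1$.
Suppose we have reached another such state, with value $x$ on $a_1$, and that
$D=\supp(x_0^{-1}x)$ has at most $n/100$ points. It suffices to reach a further such state in which $|D|$ has
grown, but by at most $\eps n$.

Put $r=\lceil2\ell\rceil$. Let $p_1,\dots,p_q$ be the first $q=\lceil\ell/\eps\rceil$ primes greater than $r$, and put
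$k=r+\sum p_i\lesssim1$. Arrange that the first handle is followed by two full blocks, of which the first is long enough to
be $k$-mixing. Randomize that block and apply (M4). This keeps $x$ and the second block, and it makes the law of
$\gamma=\phi(b_1)$ $k$-mixing.

Condition on $\gamma$ having prescribed disjoint cycles of lengths $p_1,\dots,p_q$ outside $D$. Consider sequences of $r$
distinct points off these cycles with at least $r/3$ entries in $D$. There are at most $2^r100^{-r/3}n^r$ of them. Each is a
segment of a cycle of $\gamma$ with conditional probability at most $2n^{1-r}$. The expected number of such segments is at most $2n(0.431)^r<1$.
So we may choose $\gamma$ such that every cycle of length at least $r$ has less than a third of its points in $D$.

A cycle length is divisible by at most $\ell$ of the $p_i$. So for some $p=p_i$, the cycles of length divisible by $p$
cover at most $\eps n$ points. Their union is nonempty, and it is the support of a power $\sigma$ of $\gamma$. By (M1) we
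can replace $x$ by $x\sigma$. The support of $x_0^{-1}x\sigma$ contains the symmetric difference of $D$ and $\supp\sigma$, and it lies
in their union. This gives the required growth.
\end{proof}

\subsection{Growth}
For a full orbit $O$, let $\cA(O)$ be the set of values $\phi(a_1)$, taken over those $\phi\in O$ whose remaining handles
form a full block. It contains the value of every simple element of an initial block that is followed by a full block. For $g>g_0$, let
$s(g)$ be the minimum of $\log|\cA(O)|$ over all full orbits of genus at least $g$. This function is nondecreasing.

We need two facts from additive combinatorics, in which $K\ge2$.
\begin{itemize}
\item[(A)] \cite[Corollary 6.20]{TV} Suppose a bipartite graph on $\cA\times\cA$ has at least $|\cA|^2/K$ edges. Then
there are sets $X,Y\subseteq\cA$ of size at least $K^{-O(1)}|\cA|$ such that each $x\in X$ and $y\in Y$ are joined by at least
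$K^{-O(1)}|\cA|^2$ paths of length three.
\item[(B)] \cite[Theorem 4.6]{T} Suppose $|XY|\le K\sqrt{|X||Y|}$. Then there is a symmetric set $H\ni1$ of size at most
$K^{O(1)}\sqrt{|X||Y|}$ such that $H^2$ and $X$ are covered by $K^{O(1)}$ left translates of $H$, and $Y$ by
$K^{O(1)}$ right translates.
\end{itemize}

\begin{prop}\label{pr:growth}
There are $m,P\lesssim1$ such that for all $g\ge3m$,
\[ \min\{s(g),\ \log n!-s(g)\}\le P\bigl(1+s(g)-s(g-m)\bigr). \]
\end{prop}

\begin{proof}
Take $g_3\ge\max(g_0,g_2)$ large enough for $6$-mixing, and put $m=g_3+g_0+1$. Let $O$ realize $s(g)$. Put $\cA=\cA(O)$ and
$K=2e^{s(g)-s(g-m)}$. Choose a state in $O$ made of three full blocks $U,V,R$, where $U$ has length $g_3$ and $R$ has
length $g_0$. Let $B$ be the set of values of simple elements of $U$.

By changing coordinates in $V$, we can give its first generator any of at least $|\cA|/K$ values, while the rest $V'$ of $V$ is
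full. Move that handle to the left of $U$ by (M2). This conjugates the value by the fixed element $\phi(\bd_U)$. Call the
result $x$. For each $x$, the simple elements of $V'$ take at least $|\cA|/K$ values $y$. We have $x,y\in\cA$, and (S) shows that
$xby\in\cA$ for every $b\in B$.

Apply (A) to the graph formed by these pairs $(x,y)$. A path $x,y_1,x_1,y$ gives the factorization
\[ xby=(xby_1)(x_1by_1)^{-1}(x_1by) \]
with all three factors in $\cA$. For fixed $x,b,y$, different paths give different factorizations. So $|XBY|\le K^{O(1)}|\cA|$.

Let $x_0$ be as in Lemma~\ref{le:near}, and put $B_0=x_0^{-1}B$, so that $1\in B_0$. Apply (B) to $Xx_0$ and $Y$. We obtain $H$, with
$\log|H|=s(g)+O(\log K)$. We also obtain subsets $X_1,Y_1\subseteq H$ of size at least $K^{-O(1)}|H|$ with
$|X_1B_0Y_1|\le K^{O(1)}|H|$. Ruzsa's triangle inequality gives
\[ |HB_0H|\le\frac{|HX_1^{-1}|\,|X_1B_0Y_1|\,|Y_1^{-1}H|}{|X_1|\,|Y_1|}\le K^{O(1)}|H|. \]
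Put $B_1=B_0\cup B_0^{-1}$. By Ruzsa's covering lemma, $HB_1$ is covered by $K^{O(1)}$ left translates of $H^2$. It follows
that $|(HB_1)^3|\le K^{O(1)}|H|$.

So $\Lambda=H\cup B_1$ satisfies $|\Lambda^3|\le K^{O(1)}|\Lambda|$ and $\log|\Lambda|=s(g)+O(\log K)$. Since it contains $B_0$, it
satisfies the other hypotheses of Theorem~\ref{th:product}, and that theorem gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alt}]
By $k$-mixing with $k=\lceil2P\rceil$, we have $s(g)\ge2P$ in some genus $g\lesssim1$. Put $S=\log n!$. As long as $S-s(g)>2P$,
Proposition~\ref{pr:growth} shows that the step from $g-m$ to $g$ multiplies $s/(S-s)$ by at least $1+1/(2P)$. This can happen only
$O(P\ell)$ times. Hence $s(g_4)\ge S-2P$ for some $g_4\lesssim1$.

Put $k=\lceil10P+10\rceil^2$, and take four consecutive full blocks. Let the first three have length $g_4$, and let $\mu_1,\mu_2,\mu_3$ be uniform on their
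sets $\cA$. Let the fourth be long enough to apply Proposition~\ref{pr:mix} to $k$-tuples, and let $\mu_4$ be the law
of its simple values. By (S), it suffices to show that $\mu_1*\mu_2*\mu_3*\mu_4$ gives positive mass to the identity.

We use Fourier inversion on $S_n$. The trivial and sign representations contribute $2$ to $n!$ times this mass. By Parseval and Cauchy--Schwarz, the
other irreducibles $\lambda$ contribute at most
\[ e^{2P}\max_\lambda\|\hat\mu_3(\lambda)\|\,\|\hat\mu_4(\lambda)\| \]
in absolute value. Parseval also gives $\|\hat\mu_3(\lambda)\|\le e^P/\sqrt{\dim\lambda}$.

Suppose the partition $\lambda$ has at most $k$ boxes outside its first row, or at most $k$ outside its first column. Then $\lambda$ occurs in the action on $k$-tuples, up to
a sign twist, so $\|\hat\mu_4(\lambda)\|\le2^{-k}$. Otherwise put $j=\sqrt k$. Then $\lambda$ contains the partition $(j,j)$, or its transpose,
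or the hook $(j+1,1^j)$. By the branching rule $\dim\lambda\ge2^{j-1}$. In both cases the displayed bound is less than $1$.
\end{proof}

\section{The product theorem}\label{se:product}

We prove Theorem~\ref{th:product}. Put $h=\log|\Lambda|$ and $\kappa=1+\log K$, and let $\mu$ be the mixing measure. The letter $\nu$ denotes any quantity
bounded by $\ell^{O(1)}\kappa$, and $c$ denotes positive absolute constants. We may assume that $h\ge\ell^A\kappa$, where $A$ is as large an absolute constant
as we like. Our goal is $\log(n!/|\Lambda|)\le\nu$.

Write $\Ent$ for Shannon entropy and $[x,y]=x^{-1}y^{-1}xy$. Let $\Ball(w)=\{x:|x|\le w\}$, and let $\dist$ be Hamming distance. We use the standard facts that
$|\Lambda^j|\le K^j|\Lambda|$ and that $\Lambda^j$ is covered by $K^j$ left translates of $\Lambda^2$.

The plan is to find in a power of $\Lambda$ a large piece of a group generated by disjoint $3$-cycles, to show that this piece is nearly a
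coordinate subspace, and then to spread it over all of $S_n$.

\subsection{Small supports carry little entropy}

\begin{lemma}\label{le:small}
If $x$ is a random element of $\Lambda^j$ with $j\lesssim1$, then
\[ \Ent(x)\le O(\ell)\,\frac hn\,\Ex|x|+\nu. \]
\end{lemma}

\begin{proof}
Put $f(w)=\log|\Lambda^4\cap\Ball(w)|$. By the covering fact, $\log|\Lambda^j\cap\Ball(w)|\le j\kappa+f(2w)$. Put
$F(w)=wh/n+\kappa\log(2+w)$, and let $M$ be the maximum of $f/F$ on $\{0,\dots,n\}$. After conditioning on $|x|$, it suffices to prove
that $M=O(\ell)$. We claim that for $w\ge1$,
\begin{equation}\label{eq:rec}
f(w)\le O(\ell)(wh/n+\kappa)+M\,F(w/2).
\end{equation}
This is enough, because $F(w)-F(w/2)\ge(wh/n+\kappa)/6$.

Put $r=\lfloor n/(64w)\rfloor$. If $r\le1$ then \eqref{eq:rec} is trivial. Otherwise choose $x_1,\dots,x_r$ uniformly in
$\Lambda^4\cap\Ball(w)$ and $m_1,\dots,m_r$ according to $\mu$, all independently. Put $\tau_i=x_i^{m_i}$. For each binary digit $b$, let
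$\pi_b$ be the ordered product of those $\tau_i$ for which digit $b$ of $i$ equals $1$. The joint entropy of the $\pi_b$ is $O(\ell)(h+r\kappa)$.

From the $\pi_b$ we form a guess for $\tau_i$. The guess sends $y$ to $y'\ne y$ if $y\pi_b=y'$ for the nonzero digits $b$ of $i$, and $y\pi_b=y$ for the other digits.
If there is no such $y'$, it fixes $y$. At each point $y$, at most one guess is nontrivial. All the guesses are correct at $y$ if $y$ lies in no support. They are also
correct if $y$ lies only in $\supp\tau_i$, and $y\tau_i$ does too. So if the $i$th guess makes $e_i$ errors, then
\[ \sum_ie_i\le4\sum_{i\ne i'}|\supp\tau_i\cap\supp\tau_{i'}|. \]
The right side has expectation at most $8r^2w^2/n$. So the average of $\Ex(4e_i)$ over $i$ is at most $w/2$.

Given the guess and $e_i$, there are at most $K^{12}e^{f(4e_i)}$ possibilities for $\tau_i$. Conditioning on the $m_i$, we get
\[ rf(w)\le O(\ell)(h+r\kappa)+\sum_i\Ex f(4e_i). \]
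Concavity of $F$ now gives \eqref{eq:rec}.
\end{proof}

\subsection{A system of triples}\label{se:triples}
Let $\eps$ be either $\ell^{-6}$ or $\ell^{-21}$.

\begin{lemma}\label{le:alpha}
There is an $\alpha\in\Lambda^{O(1)}$ whose support $U$ satisfies $\eps^2n/4\le|U|\le3\eps n$, and such that all but $O(\eps|U|)$ points of $U$ lie in
$3$-cycles of $\alpha$.
\end{lemma}

\begin{proof}
Take $\tau\in\Lambda$ with $\eps n/2\le|\tau|\le\eps n$. Put $\tau'=\tau^m$, with $m$ drawn from $\mu$, and put $\alpha=[\tau,\tau']$. Let $I$ be the intersection of the supports of $\tau$ and $\tau'$. Then
$U\subseteq I\cup I\tau\cup I\tau'$. Call $y\in I$ bad if $\tau'$ moves one of $y\tau^{\pm1}$, or if $\tau$ moves one of $y\tau'^{\pm1}$. Each other $y\in I$ gives
its own $3$-cycle $(y,\,y\tau',\,y\tau)$ of $\alpha$.

Let $b$ be the number of bad points. Mixing gives $\Ex|I|\ge(1-1/n)|\tau|^2/n$ and $\Ex b\le10\eps|\tau|^2/n$. So some $m$ satisfies
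$|I|-b/(40\eps)\ge\eps^2n/8$, and this $m$ works.
\end{proof}

Let $Q$ be the set of supports of the $3$-cycles of $\alpha$. We call these \dfn{triples}.

Two $3$-cycles $a,b$ generate a metabelian group, unless their supports share exactly one point. In that case they generate $A_5$, and the pair is unique
up to relabeling. Since $A_5$ is perfect, there is a word $W(a,b)$ in the second derived subgroup of the free group that conjugates $a$ to $a^{-1}$ in
this case. It is trivial in all the other cases. For $\rho\in S_n$ define
\[ \beta_\rho=W(\alpha,\alpha^\rho),\qquad \alpha_\rho=\alpha^{\beta_\rho}. \]
Put $s(B,\rho)=-1$ if $\rho$ moves exactly two points of the triple $B$, and $s(B,\rho)=1$ otherwise.

Call $B$ \dfn{regular} for $\rho$ if $y\rho^{\pm1}\notin U$ for each $y\in B$ moved by $\rho$. In that case $B\cup B\rho$ is invariant under $\alpha$ and $\alpha^\rho$. They act
on it as two $3$-cycles, whose common points are the points of $B$ fixed by $\rho$. So $\beta_\rho$ preserves $B$, and $\alpha_\rho=\alpha^{s(B,\rho)}$ on $B$.

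Let $\delta(\rho)$ be the number of points of $U$ outside the regular triples. Off those triples, $\alpha_\rho$ moves exactly $\delta(\rho)$ points. Suppose $|\rho_0|\le n/100$
and $\rho=\rho_0^m$ with $m$ drawn from $\mu$. Then $\Pr(y\rho=y')\le1/n$ for $y\ne y'$, and so
\begin{equation}\label{eq:delta}
\Ex\,\delta(\rho)=O(\eps|U|).
\end{equation}

Fix $\tau_0\in\Lambda$ with $n/200\le|\tau_0|\le n/100$. By $6$-mixing, a random $\mu$-conjugate of $\tau_0$ gives two specified triples different signs with
probability at least $c$. So we can fix conjugates $\rho_1,\dots,\rho_b\in\Lambda^3$, with $b=O(\ell)$, such that the sign vectors $(s(B,\rho_i))_i$ are distinct and
$\sum\delta(\rho_i)=O(\ell\eps|U|)$. Write $\beta_i=\beta_{\rho_i}$ and $\alpha_i=\alpha_{\rho_i}$, and put $\alpha_0=\alpha$.

Discard every triple that is irregular for some $\rho_i$. Also discard $B$ if there is a different triple on which $\alpha_i=\alpha^{s(B,\rho_i)}$ for all $i\ge1$. The latter triple must be one of the
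irregular ones, and it accounts for only one $B$. So the set $Q'$ of remaining triples covers all but $O(\ell\eps|U|)$ points of $U$.

Let $E\cong\F_3^{Q'}$ be generated by the $3$-cycles of $\alpha$ on $Q'$. Let $P\le S_n$ consist of the permutations that act as a power of $\alpha$ on each triple in $Q'$, and
let $p\colon P\to E$ be restriction. By construction:
\begin{itemize}
\item[(i)] A permutation that commutes with $\alpha_0,\dots,\alpha_b$ lies in $P$.
\item[(ii)] The $\beta_i$ normalize $P$ and $E$. They act on $E$ by diagonal sign matrices, and the resulting characters on the coordinates are pairwise distinct.
\item[(iii)] $\dist(\alpha_i,E)=O(\ell\eps|U|)$ for all $i$.
\end{itemize}

\begin{lemma}\label{le:signal}
There is a random element $\gamma\in\Lambda^{O(1)}$ with
\[ \Ex\dist(\gamma,E)=O(\ell\eps|U|),\qquad \Ent(\gamma)\ge\frac{c\,|U|\,h}{\ell^2n}-2. \]
\end{lemma}

\begin{proof}
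By mixing, $O(\ell)$ suitable translates $T_j$ of $\supp\tau_0$ by elements of $\Lambda$ separate points. Let $x$ be uniform in $\Lambda$. The sets $T_jx$ determine $x$, so one of
them has entropy at least $ch/\ell$. That set is the support $Y$ of a random conjugate $\rho_0\in\Lambda^5$ of $\tau_0$. Draw $m$ independently from $\mu$, and put
$\gamma=\alpha_\rho$ with $\rho=\rho_0^m$. The first claim follows from \eqref{eq:delta}.

Now fix $\rho_0$ and a point $y$, and put $\theta=|\tau_0|/n$. Consider the event that $ym$ lies in a triple and that $\gamma$ and $\alpha$ differ at $ym$. By $4$-mixing its probability is
\[ \frac{3|Q|}{n}\bigl(q_y+O(\eps)\bigr),\qquad
q_y=\begin{cases}2\theta(1-\theta)&\text{if }y\in Y,\\ \theta^2&\text{if }y\notin Y.\end{cases} \]
Here $q_y$ is the chance that exactly two points of the triple are moved by $\rho$, and the error term accounts for irregularity.

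The two values of $q_y$ differ by at least $1/200$. So by Chernoff's bound, $k=O(\ell n/|U|)$ independent samples $(m,\gamma)$ determine $Y$ with probability at least $1-1/n$. Fano's
inequality gives $\Ent(Y)\le k\,\Ent(\gamma)+2$.
\end{proof}

\subsection{Coordinate subspaces}
We use the theorem of Gowers, Green, Manners and Tao \cite[Theorem 1.1]{GGMT}. It says that a nonempty set $X\subseteq\F_3^N$ with $|X+X|\le K'|X|$ is covered by $(2K')^{O(1)}$ cosets
of a subspace of size at most $|X|$.

\begin{lemma}\label{le:coord}
Let $P'$ be either $P$ or $E$, and put $X_j=p(\Lambda^j\cap P')$. There is a set $Q''\subseteq Q'$ such that $E''=\F_3^{Q''}$ has the following properties. For
$j=O(1)$ the set $X_j$ is covered by $e^\nu$ cosets of $E''$. Conversely, $E''$ is covered by $e^\nu$ translates of $X_4$.
\end{lemma}

\begin{proof}
The set $X_j$ is covered by $K^j$ translates of $X_4$. In particular $|X_4+X_4|\le K^8|X_4|$. So $X_4$ is covered by $e^{O(\kappa)}$ cosets of a subspace $V$ with $|V|\le|X_4|$.
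One of these cosets meets $X_4$ in at least $e^{-O(\kappa)}|V|$ points. By Ruzsa's covering lemma, $V$ is covered by $e^{O(\kappa)}$ translates of $X_4$.

For subspaces put $D(V_1,V_2)=2\dim(V_1+V_2)-\dim V_1-\dim V_2$. Let $\Delta$ be the group of sign matrices generated by the $\beta_i$. Each $\sigma\in\Delta$ is induced by a product of at
most $b$ of the $\beta_i$. Hence $\sigma X_4\subseteq X_{O(b)}$, and this set is covered by $e^{O(b\kappa)}$ cosets of $V$. But $\sigma X_4$ is dense in a coset of $\sigma V$. It follows that
$D(V,\sigma V)=O(b\kappa)$.

The function $V_1\mapsto|\Delta|^{-1}\sum_\sigma D(V_1,\sigma V)$ is submodular and $\Delta$-invariant. So the sum $E''$ of all its minimizers is a $\Delta$-invariant minimizer.
Its value at $E''$ is $D(E'',V)$, and comparison with its value at $V$ gives $D(E'',V)=O(b\kappa)$. By (ii), an invariant subspace is a coordinate subspace.
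\end{proof}

\subsection{The set $\Lambda$ is large}
Take $\eps=\ell^{-6}$, and let $\gamma$ be as in Lemma~\ref{le:signal}. Since $E$ is abelian, (iii) gives $\Ex|[\gamma,\alpha_i]|=O(\ell\eps|U|)$. By Lemma~\ref{le:small}, the tuple
$\Phi=([\gamma,\alpha_i])_{0\le i\le b}$ satisfies
\[ \Ent(\Phi)\le O(\ell^3\eps)\,|U|h/n+\nu. \]
If $\gamma$ and $\gamma'$ give the same $\Phi$, then $\gamma'\gamma^{-1}$ commutes with every $\alpha_i$. By (i) it lies in $P$.

Apply Lemma~\ref{le:coord} with $P'=P$. For each value of $\Phi$ fix one element $\gamma_\Phi$ that gives this value. Let $\Phi'$ consist of $\Phi$ and the coset of $p(\gamma\gamma_\Phi^{-1})$ modulo $E''$. Then
$\Ent(\Phi')\le\Ent(\Phi)+\nu$.

Let $\gamma'$ be a copy of $\gamma$ that is conditionally independent of it given $\Phi'$. Then $\gamma'\gamma^{-1}$ is trivial on the triples of $Q'\setminus Q''$. So
$\Ex|\gamma'\gamma^{-1}|\le3|Q''|+O(\ell\eps|U|)$. We also have $\Ent(\gamma\mid\Phi')\le\Ent(\gamma'\gamma^{-1})$. Lemmas~\ref{le:small} and~\ref{le:signal} now give
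\[ \frac{c\,|U|\,h}{\ell^2n}\le O(\ell)\frac{|Q''|\,h}{n}+O(\ell^{-3})\frac{|U|\,h}{n}+\nu. \]
The left side is at least $ch/\ell^{14}$, so the last two terms are negligible. Hence $|Q''|\ge c|U|/\ell^3\ge cn/\ell^{15}$. Lemma~\ref{le:coord} gives $|Q''|\le h+\nu$, and therefore
\[ h\ge n/\ell^{16}. \]

\subsection{Many independent $3$-cycles}
Repeat the construction of Section~\ref{se:triples}, this time with $\eps=\ell^{-21}$. Now $\Ent(\gamma)\ge c|U|/\ell^{18}$. Write $\gamma=e\eta$, where $e\in E$ is nearest to $\gamma$. Counting permutations by the size of
their support gives
\[ \Ent(\eta)\le O(\ell)+\ell\,\Ex|\eta|=O(|U|/\ell^{19}). \]
So some value of $\eta$ is shared by at least $\exp(c|U|/\ell^{18})$ values of $\gamma$. The quotients $\gamma'\gamma^{-1}$ of these values lie in $E\cap\Lambda^{O(1)}$.

Apply Lemma~\ref{le:coord} with $P'=E$. Since $\kappa\le n/\ell^{A-1}$, we get $|Q''|\ge n/\ell^{61}$. Moreover $E''$ has a subset $X$ of density at least $e^{-\nu}$ with $X-X\subseteq\Lambda^8$. We claim that
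\begin{equation}\label{eq:cover}
E''\subseteq\Lambda^{O(\ell)}\Ball(\nu).
\end{equation}

Let $v\in E''$ have support $S\subseteq Q''$. Some coset of $\F_3^S$ meets $X$ in density at least $e^{-\nu}$. The difference of two uniform elements of that coset agrees with $v$ on at least a
quarter of $S$, except with probability $e^{-|S|/72}$. So if $|S|>144\nu$, some element of $X-X$ is supported in $S$ and agrees with $v$ on at least a quarter of $S$. Subtract it from $v$, and repeat
$O(\ell)$ times. This proves \eqref{eq:cover}.

\subsection{Routing}
It remains to prove the next lemma. Its proof follows the method of routing along random walks; compare \cite{ACG}.

\begin{lemma}\label{le:route}
Every product of disjoint $3$-cycles is a product of $\lesssim1$ elements of the groups $(E'')^m$ with $m\in\Lambda$.
\end{lemma}

\begin{proof}
Let $\Pi_m$ be the doubly stochastic matrix that averages over each set $Bm$ with $B\in Q''$. It is an orthogonal projection. For $f$ of mean zero, $2$-mixing gives
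$\Ex\|\Pi_mf\|^2\le(1-|Q''|/n)\|f\|^2$. So there are $m_1,\dots,m_s\in\Lambda$, with $\ell\le s\lesssim1$, such that all entries of $\Pi_{m_1}\cdots\Pi_{m_s}$ are at least $1/(2n)$. Regard these
matrices as the steps of a random walk.

For each of the given $3$-cycles, independently, choose a uniform point $u$. Run a walk from each of its three points, conditioned to end at $u$. The law of each walk is at most twice
the unconditioned law. Collect the sets $Bm_j$ in which these walks take their $j$th steps, for all $j$. They form a connected hypergraph with at most $3s$ edges, and it contains the three points.

A given point lies in at most $6s$ of these hypergraphs on average. By Chernoff's bound we can arrange that every point lies in $O(s)$ of them. So the hypergraphs can be sorted into $O(s^2)$
families, each consisting of pairwise disjoint ones.

The $3$-cycles on the edges of a connected hypergraph generate the alternating group on its $O(s)$ vertices. Any $3$-cycle there is a word of length $O(s^3)$ in them: conjugate a generator along a
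shortest path in the action on ordered triples of vertices. Within a family these words have disjoint supports, so they can be carried out simultaneously. Each round of letters costs one element from
each of the groups $(E'')^{m_j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:product}]
Every permutation is a product of two involutions. So up to an element of $\Ball(4)$, it is a product of two even involutions. Each of those is a product of two elements of the kind treated in
Lemma~\ref{le:route}. Balls are invariant under conjugation, so \eqref{eq:cover} gives $S_n=\Lambda^j\Ball(\nu)$ for some $j\lesssim1$. Hence $\log n!\le h+\nu$.
\end{proof}

\end{document}
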